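# Quantum Satake in Kac–Moody type: the symmetrizable and generic case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elias and Thomas realized the representations of $U_q(\mathfrak{sl}_n)$ as singular Soergel bimodules, using a deformation special to type $A$. In this paper we prove a quantum Satake equivalence for every symmetrizable Kac–Moody algebra $\mathfrak g$, with $q$ transcendental. Symmetric polynomials are replaced by the Rees ring of the completed character ring. We single out the *perverse* bimodules over this ring by flag conditions involving only the root datum. Modulo the morphisms that vanish on the special fibre, they form a monoidal category equivalent to the integrable $U_q(\mathfrak g)$-modules in category $\mathcal O$. In affine type this is a monoidal, quantum form of double affine Satake, over a ring of theta functions. Along the way we obtain analogues of Soergel's conjecture and of the Hom formula.

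## 1. Introduction

### 1.1. Geometric Satake and infinite Weyl groups

Geometric Satake [MV] realizes representations of a reductive group as perverse sheaves. Equivariant cohomology turns these sheaves into bimodules over the invariants of the Weyl group $W$, and turns convolution into tensor product [BeF, El]. Elias [El] discovered that the bimodules can be $q$-deformed in type $A$. Elias and Thomas [ET] proved that the deformed bimodules recover $U_q(\mathfrak{sl}_n)$ for all $n$ and generic $q$. Their deformation uses the cycle in the affine Dynkin diagram. Cautis and Kamnitzer [CK] proposed $K$-theory as a replacement in other finite types and treated $SL_n$; see also [Eb, EE].

Much less is known for Kac–Moody groups. The Satake isomorphism for functions is due to [BK, GR], and weight spaces have been studied through transversal slices [BrF, N]. Bouthier and Vasserot [BV] recently proved an equivalence of abelian categories in affine type, leaving the monoidal structure aside. We know of no monoidal Satake equivalence, classical or quantum, in the literature for infinite types.

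Soergel's method meets two obstacles here. An infinite Weyl group has too few invariant polynomials, and its affinization is not a Coxeter group, so there are no Bott–Samelson bimodules. On the other hand, $W$ always has many *exponential* invariants [Lo], namely the characters of integrable modules. These are what we use.

### 1.2. The quantum deformation

Let $X$ be the weight lattice and $Z$ the Rees ring of $W$-invariant formal characters. It is graded by $X$, with Rees parameters $u_1,\dots,u_r$. A weight $\mu$ acts on formal exponentials by $x^\xi\mapsto q^{2(\xi,\mu)}x^\xi$. This is the only way in which $q$ enters.

A $Z$-bimodule is *perverse* if it is free, if it splits after base change into graphs of these translations, and if its fibre at $u=0$ has two opposite standard flags in prescribed degrees (Definition 2.1). The flags imitate Soergel's [So], and the degrees imitate the Mirković–Vilonen criterion for perversity. The definition does not mention the quantum group.

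We prove the following for every symmetrizable $\mathfrak g$; the full statement is Theorem 5.6.

- There is a full, essentially surjective monoidal functor $\mathbb V$ from perverse bimodules to integrable $U_q(\mathfrak g)$-modules. It kills exactly the morphisms that vanish at $u=0$.
- Each irreducible module $L(\lambda)$ comes from a unique perverse bimodule $B_\lambda$. Tensor products of these bimodules decompose with the multiplicities of $\mathfrak g$.
- The morphisms of degree $\xi$ between the bimodules attached to $V$ and $V'$ form the space
$$\prod_{\zeta\text{ dominant},\ \zeta\le\xi}\operatorname{Hom}_{U_q(\mathfrak g)}\big(L(\zeta)\otimes V,\ L(\zeta)\otimes V'\big).$$

The last formula is a Kac–Moody analogue of the morphism spaces predicted in [CK]. For $GL_n$ we recover the generating bimodules of [ET], with the determinant inverted (§7.2).

Here is a sketch. The two flags produce the Chevalley generators, the coproduct, and half of the relations $[E_i,F_j]=0$. The other half is forced by the deformation in $u$. Conversely, a module gives one explicit bimodule for each simple root, and we must glue these into a free $Z$-module. Conjugation by a Gaussian raises the $u$-adic order of the obstruction, which must therefore vanish. The obstructions to lifting morphisms vanish by the BGG resolution and complete reducibility.

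Several ingredients are borrowed. Reduction to rank one is the method of [BeF], and the Rees construction is Vinberg's [Vi]. The ordering of the simple roots and the products of $q$-exponentials come from quantum Whittaker theory [Et, Se]. The infinite product in §4.3 is of the kind used in [ABRR, FFJMM]. Lemma 3.1(b) is the familiar triple exponential formula for a simple reflection, and Lemma 6.2 is close to the Chevalley restriction theorem of [EK].

### 1.3. Remarks on what is not proven

Our equivalence is algebraic, as in [ET]. We do not compare perverse bimodules with the sheaves of [BV], and we do not treat roots of unity. The Hom formula is an isomorphism of vector spaces. Outside finite type the quotient cannot be dropped, because $Z$ has nonconstant elements of degree zero.

## 2. Perverse bimodules from the character ring

We fix conventions for the quantum group, and then define the Soergel side.

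### 2.1. Root data and the quantum group

Fix a symmetrizable generalized Cartan matrix $(a_{ij})_{1\le i,j\le r}$. Fix a lattice $X$ with roots $\alpha_i\in X$ and coroots $\alpha_i^\vee\in X^*$ such that $\langle\alpha_i^\vee,\alpha_j\rangle=a_{ij}$. For a weight $\mu$ we write $\mu_i=\langle\alpha_i^\vee,\mu\rangle$.

We assume that there are $\omega_i\in X$ dual to the coroots and $\omega_i^\vee\in X^*$ dual to the roots. We also fix a nondegenerate symmetric rational form with $(\alpha_i,\mu)=d_i\mu_i$, where $d_i\in\mathbb Z_{>0}$. Such data exist for every matrix: take $X$ free on the $\alpha_i$ and $\omega_i$, with $(\omega_i,\omega_j)=0$.

Let $Q^+=\sum\mathbb N\alpha_i$, with height $|\gamma|$ and associated order $\le$. Let $X^+$ be the set of dominant weights. Define
$$\epsilon_i=\omega_i^\vee+\sum_{j<i}a_{ij}\omega_j^\vee,\qquad \epsilon_i'=\alpha_i^\vee-\epsilon_i,\qquad \kappa_-(\mu)=-\sum_i\epsilon_i(\mu)\omega_i,\qquad \kappa_+(\mu)=\mu+\kappa_-(\mu).$$
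For $j<i$, $j=i$, $j>i$, the values of $\epsilon_i(\alpha_j)$ are $a_{ij},1,0$, and those of $\epsilon'_i(\alpha_j)$ are $0,1,a_{ij}$.

We work over $\Bbbk=\mathbb Q(q^{1/\ell})$ with $\ell$ sufficiently divisible, and put $p_i=q^{2d_i}$. On an $X$-graded space $V$, a function of $h$ denotes the operator obtained by substituting $h=\mu$ on $V_\mu$. Set
$$K_\xi=q^{2(\xi,h)},\qquad \Gamma=q^{(h,h)},\qquad D_i=p_i^{\epsilon_i(h)},\qquad D_i'=p_i^{\epsilon_i'(h)}.$$

Call $V$ *bounded* if its weight spaces are finite-dimensional and its weights lie in finitely many sets $\lambda-Q^+$. Let $\mathcal O_{\rm int}$ be the category of bounded integrable modules over $U=U_q(\mathfrak g)$. It is semisimple, with simple objects $L(\lambda)$ for $\lambda\in X^+$ [Lu, §6.2].

Choose a rational bilinear form with $\mathsf b(\alpha_i,\cdot)=d_i\epsilon_i$ and $\mathsf b(\mu,\nu)+\mathsf b(\nu,\mu)=(\mu,\nu)$. We use the generators
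$$e_i=-(p_i-1)^2E_i\,q^{\mathsf b(h,\alpha_i)},\qquad f_i=F_i\,q^{\mathsf b(\alpha_i,h)},\qquad \hat e_i=\Gamma^{-1}e_i\Gamma .$$
The relations for $[E_i,F_j]$ become
$$e_if_i-p_i^{-1}f_ie_i=(p_i-1)(1-K_{\alpha_i}),\tag{2.1}$$
$$[e_i,f_j]=0\quad(j<i),\tag{2.2}$$
$$[\hat e_j,f_i]=0\quad(j<i).\tag{2.3}$$
For locally nilpotent operators these imply the Serre relations [KMPY, Appendix B].

The standard coproduct is $E_i\mapsto 1\otimes E_i+E_i\otimes q^{(\alpha_i,h)}$ and $F_i\mapsto F_i\otimes1+q^{-(\alpha_i,h)}\otimes F_i$. Conjugating it by the operator $q^{-\mathsf b(\mu,\mu')}$ on $V_\mu\otimes V'_{\mu'}$ gives
$$\Delta e_i=1\otimes e_i+e_i\otimes D_i',\qquad \Delta f_i=1\otimes f_i+f_i\otimes D_i.\tag{2.4}$$
A bicharacter twist does not change the monoidal category, so we use (2.4).

### 2.2. The character ring

Let $R=\bigoplus_{\xi\in X}y^\xi\,\Bbbk[[z_1,\dots,z_r]]$, graded by $\xi$. For $\gamma\in Q^+$, read $y^\xi z^\gamma$ as the formal exponential $x^{\xi-\gamma}$ placed in degree $\xi$. Thus $R^\xi$ consists of the sums $\sum_{\nu\le\xi}c_\nu x^\nu$.

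Let $Z_i\subset R$ be the graded subring of sums with $c_{s_i\nu}=c_\nu$, and let $Z=\bigcap_iZ_i$. Put $u_i=y^{\alpha_i}z_i\in Z$ and $\mathfrak u=(u_1,\dots,u_r)$.

For $\xi\in X^+$ let $m_\xi\in Z^\xi$ be the sum over the orbit $W\xi$. Every element of $Z^\xi$ is uniquely a sum $\sum c_\gamma u^\gamma m_{\xi-\gamma}$, over those $\gamma\in Q^+$ with $\xi-\gamma$ dominant. The same holds for $Z_i$, with $s_i$-orbit sums and the condition $(\xi-\gamma)_i\ge0$. Hence
$$A:=Z/\mathfrak u=\Bbbk[X^+]\ \subset\ A_i:=Z_i/\mathfrak u=\Bbbk[y^\xi:\xi_i\ge0]\ \subset\ R/\mathfrak u=\Bbbk[X].$$
*Over $Z$, $Z_i$ and $R$, all direct sums, free modules and tensor products are $\mathfrak u$-adically completed in each degree.*

Let $T_\mu$ be the graded automorphism $x^\nu\mapsto q^{2(\nu,\mu)}x^\nu$ of $R$. It fixes the $u_i$. Let $R_\mu$ be $R$ with the right action twisted by $T_\mu$. The characters $T_\mu|_A$ are distinct, so every $(R,Z)$-linear map between sums of the $R_\mu$ preserves $\mu$.

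### 2.3. Perverse bimodules

**Definition 2.1.** Let $B$ be a graded $Z$-bimodule on which $\Bbbk[u_1,\dots,u_r]$ acts centrally, and let $\bar B=B/\mathfrak uB$. We call $B$ *perverse* if the following hold.

1. $B$ is free as a left module, and $R\otimes_ZB\cong\bigoplus_\mu V_\mu\otimes R_\mu$ as a graded $(R,Z)$-bimodule, for a bounded space $V$.
2. $\bar B$ has a *lower basis*. This is a homogeneous left $A$-basis whose members $b$ carry weights $\operatorname{wt}b\in X$, with $\deg b=\kappa_-(\operatorname{wt}b)$ and
$$b\,a\in T_{\operatorname{wt}b}(a)\,b+\sum_{\operatorname{wt}b'<\operatorname{wt}b}Ab'\qquad(a\in A).$$
3. $\bar B$ has an *upper basis*, defined in the same way with $\kappa_+$ and $>$.

Let $\mathcal P$ be the category of perverse bimodules and bimodule maps of degree zero.

The space $V$ is canonical: it is $\mathbb V(B):=(\Bbbk[X]\otimes_A\bar B)^0$. We view $B$ inside $V\otimes R$, whose degree $\xi$ part is $y^\xi V[[z]]$. On $\bar B$, the right action of $y^\xi$ is $y^\xi K_\xi$.

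Products of lower bases are lower bases, because $\kappa_-$ is linear, and likewise for upper bases. Condition 1 is also stable under $\otimes_Z$. Hence $\mathcal P$ is monoidal, and $\mathbb V(B\otimes_ZB')=\mathbb V(B)\otimes\mathbb V(B')$.

## 3. Calculations on the special fibre

In this section we extract the operators $e_i$ and $f_i$ from the two flags.

Write $V[\,\cdots]$ for the sum of the weight spaces satisfying a condition. The *weights* of an operator are those of its nonzero homogeneous components. Its *$i$-part* and *$ij$-part* collect the components with weights in $\mathbb Z\alpha_i$ and in $\mathbb Z\alpha_i+\mathbb Z\alpha_j$. Taking these parts is multiplicative on operators whose weights lie in a fixed orthant for the simple roots. A *coset* of $V$ is the sum of the weight spaces in a class of $X/\mathbb Z\alpha_i$.

### 3.1. Strings

Write $(p)_k=(1-p)\cdots(1-p^k)$. With $p=p_i$, put
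$$\mathbf e_i(t)=\sum_k\frac{(-1)^kp^{k(k-1)/2}}{(p)_k}t^k,\qquad\text{so that}\quad \mathbf e_i(t)^{-1}=\sum_k\frac{t^k}{(p)_k},\quad \mathbf e_i(t)=(1-t)\,\mathbf e_i(pt).\tag{3.1}$$
Set $g_i=\mathbf e_i(f_i)$, $g_i^+=\mathbf e_i(e_i)^{-1}$ and $\hat g_i^+=\mathbf e_i(\hat e_i)^{-1}$.

A bounded space with locally nilpotent $e_i,f_i$ satisfying (2.1) is a direct sum of *strings* $v_0,\dots,v_m$. The set of weights of a string is $s_i$-stable, and
$$f_iv_k=v_{k+1},\qquad e_iv_k=-p^{1-k}(1-p^k)(1-p^{m-k+1})\,v_{k-1}.\tag{3.2}$$

**Lemma 3.1.** *On such a space the following hold.*

(a) *$g_iV[\epsilon_i\ge-k]=g_i^+V[\epsilon_i'\le k]$. We call this subspace $\mathcal F^i_k$.*

(b) *The operator $\dot s_i=\hat g_i^+g_i^{-1}g_i^+$ maps $V_\mu$ to $V_{s_i\mu}$.*

(c) *On a string, the successive nonzero steps of $\mathcal F^i$ are spanned by the $K_{\omega_i}^ag_iv_0$ with $0\le a\le j$, for $j=0,\dots,m$.*

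*Proof.* Work on one string and put $K=K_{\omega_i}$. Let $V^\uparrow$ be the flag with steps $\langle v_0,\dots,v_j\rangle$, and $V^\downarrow$ the flag with steps $\langle v_m,\dots,v_{m-j}\rangle$.

By (3.1), $K^ag_iK^{-a}$ is $g_i$ times a polynomial of degree $a$ in $f_i$. This proves (c). In the same way, $g_i^+V^\downarrow$ is generated from its first line by $K$, while $g_i^{-1}V^\uparrow$ and $(\hat g_i^+)^{-1}V^\downarrow$ are generated from their first lines by $K^{-1}$.

The ratio of the coefficient of $v_{k-1}$ to that of $v_k$ is $-p^{1-k}(1-p^k)$ in both $g_iv_0$ and $g_i^+v_m$. It is $1-p^k$ in both $g_i^{-1}v_0$ and $(\hat g_i^+)^{-1}v_m$. Hence
$$g_iV^\uparrow=g_i^+V^\downarrow,\qquad g_i^{-1}V^\uparrow=(\hat g_i^+)^{-1}V^\downarrow .$$
The first equality gives (a), since $\epsilon_i'(s_i\mu)=-\epsilon_i(\mu)$. Together they show that $\dot s_i$ exchanges the two flags, which gives (b). ∎

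### 3.2. From flags to operators

Let $B$ be perverse and $V=\mathbb V(B)$. Write the members of a lower basis as $b=y^{\kappa_-(\operatorname{wt}b)}\bar b$. The $\bar b$ form a basis of $V$ in which the $K_\xi$ are triangular. When a weight vector is expanded in this basis, every maximal weight that occurs equals its weight. So the $\bar b$ with $\operatorname{wt}b\le\mu$ span $V[\le\mu]$.

It follows that $\bar b=gv_b$ for a weight basis $\{v_b\}$, where $g$ and $g^{-1}$ are lower unitriangular. An upper basis gives an upper unitriangular $g^+$ in the same way.

**Proposition 3.2.** *There are unique locally nilpotent $e_i,f_i$ on $V$, satisfying (2.1), such that*
$$\bar B^\xi=y^\xi\bigcap_i\mathcal F^i_{\xi_i},\qquad \mathcal F^i_k=gV[\epsilon_i\ge-k]=g^+V[\epsilon_i'\le k].\tag{3.3}$$
*The $i$-parts of $g$ and $g^+$ are $g_i$ and $g_i^+$. For $j<i$, the $ij$-part of $g$ is $g_jg_i$, and (2.2) holds.*

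*Proof.* Let $\mathcal F^i_k$ be the union of the $y^{-\xi}\bar B^\xi$ with $\xi_i=k$. The two bases give (3.3), and the right action gives $K_\xi\mathcal F^i_k\subset\mathcal F^i_{k+\xi_i}$ for $\xi\in X^+$.

The $K_\xi$ with $\xi\in X^+$ and $\xi_i=0$ separate cosets, so $\mathcal F^i_k$ is graded by cosets. Therefore (3.3) remains true when $g$ and $g^+$ are replaced by their $i$-parts. These $i$-parts are determined by $\mathcal F^i$, since a unitriangular operator preserving the opposite flag is $1$. Comparing dimensions in the two descriptions gives $\dim V_\mu=\dim V_{s_i\mu}$. In particular, cosets are finite-dimensional.

Let $c$ be the $i$-part of $g$, and put $K=K_{\omega_i}$. Since $K\mathcal F^i_k\subset\mathcal F^i_{k+1}$, we have $c^{-1}Kc=K(1-f_i)$ for an operator $f_i$ of weight $-\alpha_i$. This equation determines $c$ recursively, and $\mathbf e_i(f_i)$ solves it. So $c=g_i$.

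Split a coset into graded Jordan blocks of $f_i$. Consider a block with top vector $v_0$, top weight $\mu$ and bottom weight $\nu$. The vector $g_iv_0\in\mathcal F^i_{-\epsilon_i(\mu)}$ has lowest weight $\nu$. The upper description therefore gives $\epsilon_i'(\nu)\le-\epsilon_i(\mu)$, that is, $\mu_i+\nu_i\le0$. The weights of the whole coset are symmetric, so equality holds for every block. Define $e_i$ by (3.2). By Lemma 3.1(a) and uniqueness, $g_i^+$ is the $i$-part of $g^+$.

Now let $j<i$. The weights of $g_j^{-1}g$ satisfy $\epsilon_j\ge0$, while $\epsilon_j(-a\alpha_j-b\alpha_i)=-a$. So the $ij$-part of $g$ is $g_jg_i$. The weights of $g_i^{-1}g$ satisfy $\epsilon_i\ge0$, hence so do those of $g_i^{-1}f_jg_i$. This says that $f_j$ preserves $\mathcal F^i$. Consequently the weights of $(g_i^+)^{-1}f_jg_i^+$ satisfy $\epsilon_i'\le0$. Since $\epsilon_i'(\alpha_i-\alpha_j)=1$, we get $[e_i,f_j]=0$. ∎

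**Lemma 3.3.** *On $\mathbb V(B\otimes_ZB')$ the operators $e_i,f_i$ are given by (2.4).*

*Proof.* We have $y^\xi v\otimes y^{\xi'}v'=y^{\xi+\xi'}K_{\xi'}v\otimes v'$. Take the product of two lower basis elements, the second of weight $\mu'$. Relative to its leading term, its term of weight $-\alpha_i$ is
$$-(1-p_i)^{-1}\big(1\otimes f_i+q^{-2(\kappa_-(\mu'),\alpha_i)}f_i\otimes1\big).$$
The power of $q$ equals $p_i^{\epsilon_i(\mu')}$. For upper bases the corresponding factor is $q^{2(\kappa_+(\mu'),\alpha_i)}=p_i^{\epsilon'_i(\mu')}$. ∎

**Lemma 3.4.** *For $V\in\mathcal O_{\rm int}$, the operators $g=g_1\cdots g_r$ and $g^+=g_r^+\cdots g_1^+$ satisfy the second equation of (3.3).*

*Proof.* If $j>i$, then $g_j$ preserves $V[\epsilon_i\ge-k]$. If $j<i$, then $g_j$ commutes with $g_i^+$ and preserves $V[\epsilon_i'\le k]$, so it preserves $\mathcal F^i_k$. The argument for $g^+$ is the mirror image. ∎

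### 3.3. Morphisms

Given $V$ and $V'$, let $Y_\beta$ be the space of all linear maps $V\to V'$ of weight $\beta$, and let $Y=\bigoplus Y_\beta$. Define
$$f_i*\phi=(f_i\phi-\phi f_i)D_i^{-1}.$$
This is the action on the internal Hom for (2.4).

Let $\mathsf L,\mathsf R$ denote left and right multiplication by $f_i$. Then $(f_i^a*\phi)D_i^a=\prod_{k=0}^{a-1}(\mathsf L-p_i^k\mathsf R)\phi$. The $q$-binomial theorem gives
$$g_i^{-1}\phi\,g_i=\sum_{a\ge0}(p_i)_a^{-1}\,(f_i^a*\phi)\,D_i^a.\tag{3.4}$$
Let $C_i(k)$ be the space of $\phi\in Y_0$ that map $\mathcal F^i_l$ into $\mathcal F^i_{l+k}$ for all $l$. By (3.4), it consists of those $\phi$ with $f_i^a*\phi=0$ for all $a\ge0$ with $a>k$.

By (3.3), the bimodule maps $\bar B\to\bar B'$ of degree $\xi$ are the $y^\xi\phi$ with
$$\phi\in C(\xi):=\bigcap_iC_i(\xi_i).$$
This space is zero unless $\xi$ is dominant.

## 4. Frames and rank one bimodules

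We now describe free modules by matrices, and determine what a perverse bimodule looks like over each $Z_i$.

### 4.1. Frames

Let $\kappa:X\to X$ be linear. Let $V\langle\kappa\rangle_{Z_i}\subset V\otimes R$ be the free $Z_i$-module generated by the spaces $y^{\kappa(\nu)}V_\nu$, and define $V\langle\kappa\rangle_Z$ likewise.

A *series* is a sum $a=\sum_{\gamma\in Q^+}z^\gamma a_\gamma$ with $a_\gamma:V\to V'$ linear. We write $\bar a$ for its constant term and $a_{\gamma,\beta}$ for the component of $a_\gamma$ of weight $\beta$. The symbol $O(N)$ stands for terms with $|\gamma|\ge N$.

Let $\mathcal G_i^\xi(\kappa)$ be the set of series $a$ such that $y^\xi a$ maps $V\langle\kappa\rangle_{Z_i}$ into $V'\langle\kappa\rangle_{Z_i}$. Explicitly, the condition is
$$a_{\gamma,\beta}=a_{\gamma+k\alpha_i,\beta},\qquad k=\big(\xi-\gamma-\kappa(\beta)\big)_i ,\tag{4.1}$$
where coefficients outside $Q^+$ are zero. Call $(\gamma,\beta)$ *$i$-admissible* if $k\ge0$. Put $\mathcal G^\xi(\kappa)=\bigcap_i\mathcal G_i^\xi(\kappa)$. We omit $\xi$ when it is zero.

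**Lemma 4.1.**

(a) *Let $a\in\mathcal G_i^\xi(\kappa)$. If $a_{\gamma,\beta}\ne0$ and $a_{\gamma',\beta}=0$ for all $\gamma'<\gamma$, then $(\gamma,\beta)$ is $i$-admissible.*

(b) *Suppose that $(\gamma,\beta)$ is $i$-admissible for every $i$ and every weight $\beta$ of an operator $c$. Then $z^\gamma c$ is the lowest order term of an element of $\mathcal G^\xi(\kappa)$.*

(c) *A series that agrees up to $O(N)$ with an element of each $\mathcal G_i^\xi(\kappa)$ agrees up to $O(N)$ with an element of $\mathcal G^\xi(\kappa)$.*

*Proof.* Part (a) follows from (4.1). For (b), multiply the component of $c$ of weight $\beta$ by $z^\gamma y^{-\eta}m_\eta$, where $\eta=\xi-\gamma-\kappa(\beta)$. For (c), remove the lowest order terms repeatedly, using (a) and (b). ∎

Suppose we are given modules $L_i=\Theta_iV\langle\kappa\rangle_{Z_i}$, with $\Theta_i$ invertible series. A *frame of type $\kappa$ to order $N$* is a series $\Theta$ such that each $\Theta_i^{-1}\Theta$ agrees up to $O(N)$ with a unit of $\mathcal G_i(\kappa)$. For $N=\infty$ we simply call it a frame. In that case $\bigcap L_i=\Theta V\langle\kappa\rangle_Z$.

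**Lemma 4.2.** *Let $\mathcal S\subset Q^+\times X$ be a submonoid containing $Q^+\times0$, and let $\Theta$ be a frame to order $N\le\infty$. Suppose that $\bar\Theta^{\pm1}$ and all $\Theta_i^{\pm1}$ are supported in $\mathcal S$. Then there is a frame to order $N$, with the same constant term, which is supported in $\mathcal S$.*

*Proof.* Suppose that $\Theta=\Theta'(1+\sum_{|\gamma|=k}z^\gamma c_\gamma)+O(k+1)$, where $\Theta'$ is supported in $\mathcal S$ and $1\le k<N$. Put $a=\Theta_i^{-1}\Theta$.

If $(\gamma,\beta)\notin\mathcal S$, then $a_{\gamma',\beta}=0$ for $\gamma'<\gamma$, and $a_{\gamma,\beta}$ is the component of $\bar a\,c_\gamma$ of weight $\beta$. By Lemma 4.1(a), each weight of $\bar a\,c_\gamma$ therefore gives a pair that is $i$-admissible or lies in $\mathcal S$. The same is true of $c_\gamma$, because each weight $\beta'$ of $\bar a^{-1}$ gives a pair $(0,\beta')$ with both properties.

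So the components of $c_\gamma$ outside $\mathcal S$ are admissible for every $i$. By Lemma 4.1(b), we can remove them by multiplying $\Theta$ on the right by an element $1+O(k)$ of $\mathcal G(\kappa)$. Iterate, and truncate if $N$ is finite. ∎

### 4.2. Local structure

Let $V$ carry $e_i,f_i$ as in §3.1. An *$i$-lattice* is a module $L=\Theta V\langle\kappa_-\rangle_{Z_i}$, with $\Theta$ an invertible series, which is stable under the right action of $Z_i$ and satisfies $\bar\Theta V[\epsilon_i\ge-k]=\mathcal F^i_k$ for all $k$.

**Proposition 4.3.**

(a) *If $B$ is perverse, then $Z_iB$ is an $i$-lattice.*

(b) *Let $L,L'$ be $i$-lattices and $\phi\in C_i(\xi_i)$. Then $\phi$ is the constant term of a series $\tilde\phi$ of weight zero with $y^\xi\tilde\phi L\subset L'$.*

*Proof.* (a) Lifting a lower basis gives $B=\Psi V\langle\kappa_-\rangle_Z$ with $\bar\Psi=g$. If $\eta\in X^+$ and $\eta_i=0$, the right action of $m_\eta$ on $Z_iB$ is bijective modulo $\mathfrak u$, hence bijective. The ring $Z$ and these $m_\eta^{-1}$ generate a dense subring of $Z_i$.

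(b) The ring $Z_i$ is topologically generated by the $u_j$, the $y^\eta$ with $\eta_i=0$, and $\theta=y^{\omega_i}(1+z_i)$. The right action of the $y^\eta$ splits $L$ and $L'$ into cosets, so we fix one coset. Let $\theta'$ denote the right action of $\theta$.

For a string with set of weights $\sigma$, put
$$\Pi_\sigma=\prod_{\mu\in\sigma}(\theta'-T_\mu\theta)\in Z_i[\theta'],\qquad\Lambda_\sigma=Z_i[\theta']/(\Pi_\sigma).$$
The coefficients lie in $Z_i$ because $\sigma$ is $s_i$-stable. By Lemma 3.1(c), $L/\mathfrak uL$ is a sum of shifts of the $\Lambda_\sigma/\mathfrak u$.

If $\sigma$ is a longest string, then $\Pi_\sigma$ kills $L$. Lifting a generator gives a map of $\Lambda_\sigma$-modules $\Lambda_\sigma\to L$, which is split injective over $Z_i$. It splits over $\Lambda_\sigma$ as well, since $\Lambda_\sigma$ is a Frobenius extension of $Z_i$. By induction, $L$ is a sum of shifts of the $\Lambda_\sigma$.

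The strings of a coset are nested. Hence $\operatorname{Hom}(\Lambda_\sigma,\Lambda_{\sigma'})$ is generated by $1$ or by $\Pi_{\sigma'}/\Pi_\sigma$, both before and after reduction modulo $\mathfrak u$. Thus every map lifts. The lift extends to $V\otimes R$, where it preserves weights. ∎

The $\Lambda_\sigma$ are the multiplicative versions of the indecomposable singular Soergel bimodules of type $\tilde A_1$.

### 4.3. The standard lattice

We also use column-finite matrices with entries in the group algebra of $X$, writing $z_j=x^{-\alpha_j}$. Call such a matrix *$i$-symmetric* if, for each $\beta$, its component of weight $\beta$ times $x^{-\kappa_-(\beta)}$ is $s_i$-invariant. This property is preserved by products and inverses. An $i$-symmetric matrix whose entries are polynomials in $z$ lies in $\mathcal G_i(\kappa_-)$.

Let $\tau=x^h\Gamma$ be the Gaussian. Conjugation by $\tau$ multiplies a component of weight $\beta$ by $x^\beta$ and conjugates it by $\Gamma$. Define
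$$P_i=\cdots(\tau^2g_i\tau^{-2})(\tau g_i\tau^{-1})\,g_i,\qquad \mathsf n_i=\tau^{-1}g_i^+\tau=\mathbf e_i(z_i\hat e_i)^{-1},\qquad \Psi_i=P_i\mathsf n_i .$$
The product converges $z$-adically, and $P_i^{-1}\tau P_i=g_i^{-1}\tau$.

**Proposition 4.4.**

(a) *The matrix $S_i=\Psi_i^{-1}\tau\Psi_i=\mathsf n_i^{-1}g_i^{-1}\tau\mathsf n_i$ is $i$-symmetric, and $g_i\mathsf n_iV\langle\kappa_-\rangle_{Z_i}=g_i^+V\langle\kappa_+\rangle_{Z_i}$.*

(b) *$L_i(V):=\Psi_iV\langle\kappa_-\rangle_{Z_i}$ is an $i$-lattice.*

*Proof.* (a) By Lemma 3.1(b),
$$S_i\tau^{-1}=\mathsf n_i^{-1}g_i^{-1}g_i^+=\mathbf e_i(z_i\hat e_i)\,\mathbf e_i(\hat e_i)\,\dot s_i .$$
The entries of $S_i$ from weight $\nu$ to weight $s_i\nu+k\alpha_i$ are thus multiples of $x^\nu c_k(z_i)$, where $c_k(z)=z^kc_k(z^{-1})$. Here $\beta=(k-\nu_i)\alpha_i$, so $(\nu-\kappa_-(\beta))_i=k$. This proves symmetry.

Both $S_i\tau^{-1}$ and its inverse are polynomial in $z_i$. Since $\kappa_+(\nu)=\nu+\kappa_-(\nu)$, symmetry says that $S_i\tau^{-1}$ maps $V\langle\kappa_+\rangle_{Z_i}$ isomorphically onto $V\langle\kappa_-\rangle_{Z_i}$.

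(b) We have $\bar\Psi_i=g_i$, so only stability under $\theta$ needs proof. The element $\theta$ acts by $x^{\omega_i}(K+z_iK')$, where $K=K_{\omega_i}$ and $K'=KK_{\alpha_i}^{-1}$. Put $C=K(1-f_i)+z_iK'$. By (3.1),
$$g_iCg_i^{-1}=K+z_i(1-f_i)K'=\tau C\tau^{-1}.$$
So $P_iCP_i^{-1}$ commutes with $\tau$ and therefore has weight zero. It equals its diagonal part $K+z_iK'$. In the basis $\Psi_i$, then, $\theta$ acts by $x^{\omega_i}\mathsf n_i^{-1}C\mathsf n_i$, which is $x^{\omega_i}$ times a polynomial in $z_i$.

On each coset, $\theta$ acts as $\pi(\tau)$, where $\pi$ is the interpolation polynomial with value $T_\mu\theta$ at $x^\mu q^{(\mu,\mu)}$. These data are permuted by $s_i$, so the coefficients of $\pi$ are $s_i$-invariant rational functions. Hence the matrix $\pi(S_i)$ of $\theta$ is $i$-symmetric. It follows that $\mathsf n_i^{-1}C\mathsf n_i\in\mathcal G_i^{\omega_i}(\kappa_-)$. ∎

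## 5. The quantum Satake functor

In this section we prove the main theorem. Two lemmas about $U$-modules are postponed to §6.

### 5.1. The functor

It remains to check (2.3). Let $\mathcal S=\{(\gamma,\beta):\beta\le\gamma\}$. For a series supported in $\mathcal S$, set
$$\rho_j(a)=\sum_{\gamma,\beta}z^{\gamma-\omega_j^\vee(\beta)\alpha_j}a_{\gamma,\beta},\qquad \kappa^j(\mu)=\kappa_-(\mu)+\omega_j^\vee(\mu)\alpha_j .$$
This is again a series, because $\omega_j^\vee$ is bounded above on the weights of a bounded space.

The map $\rho_j$ is conjugation by $z_j^{-\omega_j^\vee(h)}$. So it is multiplicative and fixes series of weight zero. It sends the elements of $\mathcal G_k^\xi(\kappa_-)$ supported in $\mathcal S$ into $\mathcal G_k^\xi(\kappa^j)$, for every $k$. For $j<i$ and $\beta=a\alpha_j-b\alpha_i$, one computes
$$\kappa^j(\beta)_j=a,\qquad\kappa^j(\beta)_i=b.\tag{5.1}$$

**Lemma 5.1.** *A perverse bimodule can be written $B=\Psi V\langle\kappa_-\rangle_Z$, with $\bar\Psi=g$ and $\Psi$ supported in $\mathcal S$. For $j<i$, the $ij$-part of the constant term $H$ of $\rho_j(\Psi)$ is*
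$$g_i\,\hat g_j^+=\hat g_j^+g_i.$$

*Proof.* Apply Proposition 4.3(b) to the identity map. This gives $Z_kB=\phi_kL_k(V)$ for series $\phi_k=1+O(1)$ of weight zero. The series $(\phi_k\Psi_k)^{\pm1}$ are supported in $\mathcal S$, so Lemma 4.2 provides $\Psi$.

The weights of $H^{\pm1}$ lie in $\mathbb N\alpha_j-\sum_{k\ne j}\mathbb N\alpha_k$, and the weight zero component of $H$ is $1$. We have $\rho_j(\phi_k\Psi_k)^{-1}\rho_j(\Psi)\in\mathcal G_k(\kappa^j)$. The constant term of $\rho_j(\phi_k\Psi_k)$ is $g_i$ for $k=i$, and $\hat g_j^+$ for $k=j$.

By Lemma 4.1(a) and (5.1), the $ij$-part of $g_i^{-1}H$ has weights in $\mathbb N\alpha_j$. Likewise, the $ij$-part of $(\hat g_j^+)^{-1}H$ has weights in $-\mathbb N\alpha_i$. So the $i$-part of $H$ is $g_i$, its $j$-part is $\hat g_j^+$, and its $ij$-part is their product in either order. ∎

The component of weight $\alpha_j-\alpha_i$ of this identity is (2.3). Combined with Proposition 3.2, Lemma 3.3 and §3.3, this proves the following.

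**Theorem 5.2.** *$\mathbb V$ is a monoidal functor $\mathcal P\to\mathcal O_{\rm int}$.*

### 5.2. Essential surjectivity

**Proposition 5.3.** *For $V\in\mathcal O_{\rm int}$, the bimodule $B(V)=\bigcap_iL_i(V)$ is perverse, and $\mathbb V(B(V))=V$.*

*Proof.* Write $L_i=L_i(V)$, and take $g,g^+$ from Lemma 3.4. It suffices to find a frame for $(L_i)$ of type $\kappa_-$ with constant term $g$. Indeed, the intersection is then free and stable under the right action of $Z$, and $g,g^+$ give lower and upper bases.

Put $P=\cdots(\tau^2g\tau^{-2})(\tau g\tau^{-1})g$. For a given $i$, write $g=g_<\,g_i\,g_>$. By (2.2), $g_<$ commutes with $g_i^+$. By (2.3), $g_>$ commutes with $\mathsf n_i$.

*Step 1: $L_i=P\mathsf n_iV\langle\kappa_-\rangle_{Z_i}$.* Let $P^{(k)}$ and $P_i^{(k)}$ be the products of the last $k$ factors, and put $Q^{(k)}=\mathsf n_i^{-1}(P_i^{(k)})^{-1}P^{(k)}\mathsf n_i$. The two commutation rules give
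$$Q^{(k+1)}=S_i\,Q^{(k)}\,(\tau^{-1}g_<\tau)\,S_i^{-1}\,g_> .$$
The matrix $g_>$ is $i$-symmetric because $\epsilon_i(\alpha_j)=0$ for $j>i$. The matrix $\tau^{-1}g_<\tau$ is $i$-symmetric because $\epsilon'_i(\alpha_j)=0$ for $j<i$.

By induction, $(Q^{(k)})^{\pm1}$ is $i$-symmetric. Its entries are polynomials in $z$, so $Q^{(k)}$ is a unit of $\mathcal G_i(\kappa_-)$. The same holds for the limit $\Psi_i^{-1}P\mathsf n_i$.

*Step 2: $gP^{-1}L_i=g_i^+V\langle\kappa_+\rangle_{Z_i}$.* The operator $g_>$ preserves $V\langle\kappa_-\rangle_{Z_i}$, and $g_<$ preserves $V\langle\kappa_+\rangle_{Z_i}$. By Step 1 and Proposition 4.4(a),
$$gP^{-1}L_i=g_<g_i\mathsf n_i\,g_>V\langle\kappa_-\rangle_{Z_i}=g_<g_i^+V\langle\kappa_+\rangle_{Z_i}=g_i^+V\langle\kappa_+\rangle_{Z_i}.$$

*Step 3: raising the order.* By Lemma 3.4, $g$ is a frame to order $1$. Suppose $\Theta$ is a frame to order $N$ with $\bar\Theta=g$.

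Modulo $\mathfrak u$, the operator $g^{-1}g^+$ is an isomorphism $V\langle\kappa_+\rangle_Z\to V\langle\kappa_-\rangle_Z$. Lift it to an isomorphism $w$ over $Z$. Then $gP^{-1}\Theta w$ is a frame of type $\kappa_+$ to order $N$ for the modules of Step 2, with constant term $g^+$.

Lemma 4.2, with the monoid $Q^+\times Q^+$, replaces it by an upper triangular frame $\Theta'$. The diagonal part of $\Theta'$ is also that of each $(g_i^+)^{-1}\Theta'$. By Lemma 4.1(c), it agrees up to $O(N)$ with a diagonal unit of $\mathcal G(\kappa_+)$. After dividing by this unit and truncating, we may assume that $\Theta'$ is unitriangular.

Condition (4.1) concerns each weight separately, so we can write
$$(g_i^+)^{-1}\Theta'=a_i+r_i,$$
where $a_i\in\mathcal G_i(\kappa_+)$ is upper unitriangular and $r_i=O(N)$ is strictly upper triangular.

Now conjugate by $\tau^{-1}$, which multiplies a component of weight $\beta>0$ by $z^\beta$. This turns $g_i^+$ into $\mathsf n_i$, turns $a_i$ into a unit of $\mathcal G_i(\kappa_-)$, and turns $r_i$ into $O(N+1)$. By Step 1, $P\,\tau^{-1}\Theta'\tau$ is a frame for $(L_i)$ to order $N+1$, with constant term $g$.

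By Lemma 4.1(c), we can adjust the new frame by a unit of $\mathcal G(\kappa_-)$ so that it agrees with $\Theta$ up to $O(N)$. The limit of these frames is the frame we need. ∎

### 5.3. Fullness

We use the following lemma, which is proven in §6.

**Lemma 5.4.** *Let $V,V'\in\mathcal O_{\rm int}$, $\zeta\in X$ and $\psi_1,\dots,\psi_r\in Y_0$. Suppose that for all $i\ne j$ and $a,b\ge0$,*
$$f_j^a*f_i^b*(\psi_i-\psi_j)=0\quad\text{whenever } b>\zeta_i\text{ and }a>\zeta_j-b\,a_{ji}.\tag{5.2}$$
*Then there is $\psi\in Y_0$ with $\psi_i-\psi\in C_i(\zeta_i)$ for all $i$.*

**Proposition 5.5.** *If $B$ and $B'$ are perverse, every homogeneous bimodule map $\bar B\to\bar B'$ lifts to a map $B\to B'$.*

*Proof.* Let $\xi$ be the degree of the map, and choose $\Psi,\Psi'$ as in Lemma 5.1. Proposition 4.3 gives lifts $\phi_i$ of weight zero with $\Psi'^{-1}\phi_i\Psi\in\mathcal G_i^\xi(\kappa_-)$. Suppose that the $\phi_i$ agree up to $O(N)$. We will make them agree up to $O(N+1)$.

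Fix $\gamma$ with $|\gamma|=N$, and put $\zeta=\xi-\gamma$. Let $\psi_i$ be the coefficient of $z^\gamma$ in $\phi_i$. Fix $j<i$ and put $\delta=\psi_i-\psi_j$. We check (5.2) for both orders of this pair.

*The first order.* By Lemma 4.1(c), all the $\Psi'^{-1}\phi_k\Psi$ agree up to $O(N)$ with one element of $\mathcal G^\xi(\kappa_-)$. Subtract it and apply Lemma 4.1(a). We find that each weight $\beta$ of $g^{-1}\delta g$ makes $(\gamma,\beta)$ either $i$-admissible or $j$-admissible.

For $\beta=-a\alpha_j-b\alpha_i$, neither holds when $a>\zeta_j$ and $b>\zeta_i-a\,a_{ij}$. The $ij$-part of $g$ is $g_jg_i$, and $D_j$ commutes with $f_i$. So (3.4) gives $f_i^b*f_j^a*\delta=0$ in this range.

*The second order.* Apply the same argument to $\rho_j(\Psi')^{-1}\phi_k\rho_j(\Psi)\in\mathcal G_k^\xi(\kappa^j)$. By Lemma 5.1 and (5.1), the operator
$$(\hat g_j^+)^{-1}g_i^{-1}\,\delta\,g_i\,\hat g_j^+$$
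has no component of weight $a\alpha_j-b\alpha_i$ with $a>\zeta_j$ and $b>\zeta_i$.

Fix $b>\zeta_i$, and put $\chi=\Gamma(f_i^b*\delta)D_i^b\,\Gamma^{-1}$. Then the weights of $(g_j^+)^{-1}\chi g_j^+$ satisfy $\epsilon_j'\le\zeta_j-b\,a_{ji}$. In other words, $\chi$ raises the filtration $\mathcal F^j$ by at most $\zeta_j-b\,a_{ji}$.

Now use the lower description of $\mathcal F^j$, together with (3.4) and $\epsilon_j(\alpha_i)=0$. We obtain $f_j^a*\chi=0$ for $a>\zeta_j-b\,a_{ji}$. Since $K_{\alpha_i}=D_iD_i'$, the operator $\chi$ is a nonzero multiple of $(f_i^b*\delta)(D_i')^{-b}$. As $D_i'$ commutes with $f_j$, we get $f_j^a*f_i^b*\delta=0$ in this range.

Lemma 5.4 now provides $\psi$. By Proposition 4.3(b), $\psi_i-\psi$ lifts to a map $Z_iB\to Z_iB'$ of degree $\zeta$. Subtract $u^\gamma$ times this lift from $y^\xi\phi_i$. After doing so for every $\gamma$ of height $N$, the $\phi_i$ agree up to $O(N+1)$. Their common limit maps $B=\bigcap Z_iB$ into $B'$. ∎

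We can now collect our results.

**Theorem 5.6.** *Let $\mathfrak g$ be any symmetrizable Kac–Moody algebra.*

1. *The monoidal functor $\mathbb V:\mathcal P\to\mathcal O_{\rm int}$ is full and essentially surjective, and it reflects isomorphisms. Its kernel is the ideal $\mathcal J$ of morphisms that vanish modulo $\mathfrak u$. Hence $\mathcal P/\mathcal J\simeq\mathcal O_{\rm int}$ as monoidal categories.*

2. *The indecomposable perverse bimodules are the $B_\lambda=B(L(\lambda))$ for $\lambda\in X^+$, and every perverse bimodule is a direct sum of these. The multiplicity of $R_\mu$ in $R\otimes_ZB_\lambda$ is $\dim L(\lambda)_\mu$, and*
$$B_\lambda\otimes_ZB_\mu\cong\bigoplus_\nu B_\nu^{\oplus[L(\lambda)\otimes L(\mu):L(\nu)]}.$$

3. *Let $B,B'$ be perverse, with images $V,V'$. The bimodule maps of degree $\xi$ form a vector space*
$$\operatorname{Hom}^\xi(B,B')\cong\prod_{\zeta\in X^+,\ \zeta\le\xi}\operatorname{Hom}_U\big(L(\zeta)\otimes V,\ L(\zeta)\otimes V'\big).$$
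*The factor indexed by $\zeta$ records the leading coefficient at $u^{\xi-\zeta}$.*

*Proof.* Lemma 6.2 below identifies $C(\zeta)$ with $\operatorname{Hom}_U(L(\zeta)\otimes V,L(\zeta)\otimes V')$. In particular, $C(0)=\operatorname{Hom}_U(V,V')$. Part 1 then follows from Theorem 5.2 and Propositions 5.3 and 5.5, since a map of free modules that is invertible modulo $\mathfrak u$ is invertible.

By part 1, a perverse bimodule is determined up to isomorphism by its image. The construction $B(-)$ commutes with direct sums, and $\operatorname{End}^0(B_\lambda)$ is local. Part 2 follows from the semisimplicity of $\mathcal O_{\rm int}$.

For part 3, consider a map that vanishes modulo $\mathfrak u^N$. Its coefficient at $u^\gamma$, for $|\gamma|=N$, lies in $C(\xi-\gamma)$. By Proposition 5.5, every such coefficient occurs. Choosing lifts and using completeness gives the isomorphism. ∎

## 6. Checking the postponed lemmas

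We use the quantum BGG resolution [HK, §3]. Fix $\zeta\in X^+$, and let $M$ be the Verma module with highest weight vector $v$ of weight $\zeta$. Let $M_w\subset M$ be the Verma submodule of highest weight $w\cdot\zeta$, and write $M_i=M_{s_i}$ and $L=L(\zeta)$. The sequence
$$\bigoplus_{\ell(w)=2}M_w\to\bigoplus_iM_i\to M\to L\to0\tag{6.1}$$
is exact, where the maps between Verma modules are signed inclusions.

The module $M_i$ is generated by $f_i^{\zeta_i+1}v$. The module $M_{s_js_i}\subset M_i\cap M_j$ is generated by $f_j^af_i^{\zeta_i+1}v$, where $a=\zeta_j+1-(\zeta_i+1)a_{ji}$. The quotient $M_i/M_{s_js_i}$ is integrable for the $j$-th copy of $\mathfrak{sl}_2$.

Let $M(\nu)^\vee$ denote a contragredient Verma module. By Frobenius reciprocity, $U$-maps $E\to M(\nu)^\vee\otimes V'$ correspond to linear maps $E\to V'$ of weight $-\nu$ that commute with all $f_i$.

Take $E=M\otimes V$. By (2.4), the $U$-maps $M\otimes V\to M^\vee\otimes V'$ correspond to maps $M\to Y$ of weight $-\zeta$ that are linear for $*$. These correspond in turn to elements $\phi\in Y_0$. Write $\Phi_\phi$ for the map attached to $\phi$. It vanishes on $M_i\otimes V$ exactly when $\phi\in C_i(\zeta_i)$.

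**Lemma 6.1.** *If $\nu_j<0$ and $E$ is integrable for the $j$-th $\mathfrak{sl}_2$, then $\operatorname{Hom}_U(E,M(\nu)^\vee\otimes V')=0$.*

*Proof.* Consider the corresponding map $E\to V'$. The top vector of a string of length $m+1$ goes to a vector of $\alpha_j^\vee$-weight $m-\nu_j\ge m+1$ that is killed by $f_j^{m+1}$. Such a vector of $V'$ is zero. ∎

**Lemma 6.2.** *For $\zeta\in X^+$ we have $C(\zeta)\cong\operatorname{Hom}_U(L\otimes V,L\otimes V')$.*

*Proof.* By the discussion above, $C(\zeta)=\operatorname{Hom}_U(L\otimes V,M^\vee\otimes V')$. The dual of (6.1) embeds $M^\vee/L$ in $\bigoplus M_j^\vee$. So Lemma 6.1 shows that every such map lands in $L\otimes V'$. ∎

*Proof of Lemma 5.4.* If some $\zeta_i<0$, take $\psi=\psi_i$ and use (5.2) with $b=0$. So assume that $\zeta$ is dominant, and put $\Phi_i=\Phi_{\psi_i}$.

By (5.2), $\Phi_i$ and $\Phi_j$ agree on $M_{s_js_i}\otimes V$. By (6.1), the restrictions $\Phi_i|_{M_i\otimes V}$ therefore glue to a map
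$$\Theta:N\otimes V\to M^\vee\otimes V',\qquad N=\sum_iM_i .$$
We must extend $\Theta$ to $M\otimes V$.

Let $\pi=(\pi_j):M^\vee\otimes V'\to\bigoplus_jM_j^\vee\otimes V'$ be the projection, and put $\Pi=(\pi_j\Phi_j)_j$. For $i\neq j$, the restriction of $\pi_j(\Phi_j-\Phi_i)$ to $M_i\otimes V$ factors through $(M_i/M_{s_js_i})\otimes V$. It vanishes by Lemma 6.1. Hence $\Pi=\pi\Theta$ on $N\otimes V$.

The composite of $\Pi$ with the next differential in the dual of (6.1) thus factors through $L\otimes V$. It vanishes by Lemma 6.1, since $w\cdot\zeta$ is not dominant for $w\ne1$. So $\Pi$ lands in the image of $\pi$.

Let $E=\{(m,m'):\Pi m=\pi m'\}$. This is an extension of $M\otimes V$ by $L\otimes V'$, and it contains the graph of $\Theta$. The quotient of $E$ by this graph is an extension of $L\otimes V$ by $L\otimes V'$. It lies in $\mathcal O_{\rm int}$, so it splits.

The preimage in $E$ of a complement is the graph of a map $\Phi_\psi$ extending $\Theta$. Then $\Phi_{\psi_i-\psi}$ vanishes on $M_i\otimes V$, that is, $\psi_i-\psi\in C_i(\zeta_i)$. ∎

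## 7. Supplementary

### 7.1. Finite and affine types

The ideal $\mathcal J$ is governed by the dominant weights $\zeta\le0$. In finite type there is only $\zeta=0$. In indecomposable affine type they are the weights $-k\delta$ with $k\ge0$, where $\delta$ is the null root [K, Theorem 4.3].

**Corollary 7.1.** *In finite type, $\mathbb V$ is itself a monoidal equivalence. In indecomposable affine type, $Z^0=\Bbbk[[x^{-\delta}]]$ and*
$$\operatorname{Hom}^0\big(B(V),B(V')\big)=\operatorname{Hom}_U(V,V')[[x^{-\delta}]].$$

*Proof.* The first claim is immediate from Theorem 5.6. For the second, $B(-)$ is a functor, so the right side maps to the left side. Each $L(-k\delta)$ is one-dimensional, so this map is bijective on leading coefficients by Theorem 5.6(3). ∎

In affine type, $Z$ is the Rees ring of $W$-invariant theta functions with nome $x^{-\delta}$. A bimodule of level $k$ has its left and right nomes differing by the factor $q^{-2k}$.

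### 7.2. Comparing with type $A$

Take the root datum of $GL_n$, and set all $u_i=1$. Then $Z$ becomes $\Bbbk[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n}$. Let $\lambda=(1^k,0^{n-k})$ and $\Lambda=\Bbbk[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_k\times S_{n-k}}$.

By Definition 2.1(1), the two actions on $B_\lambda$ factor through the map $a\otimes a'\mapsto aT_\lambda(a')$ to $\Lambda$. This map is surjective, as one sees from power sums and the determinant.

So $B_\lambda|_{u=1}$ is a $\Lambda$-module that is free of rank $\binom nk$ over the symmetric Laurent polynomials. It is therefore a maximal Cohen–Macaulay module of rank one over the regular factorial ring $\Lambda$, and hence is isomorphic to $\Lambda$.

Its right action is twisted by $x_i\mapsto q^2x_i$ for $i\le k$. This is the generating bimodule $R^{\widehat{0,k}}$ of [ET] for the $q$-deformed realization, with $x_1\cdots x_n$ inverted.
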